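# Projective manifolds with dual defect at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth complex projective varieties of dual defect at least three, in all dimensions and codimensions. They are the scrolls of that defect, the spinor tenfold, its smooth hyperplane section, and fibrations in spinor tenfolds over a curve. In particular, a nonlinear manifold of Picard number one has dual defect at most four, as conjectured by Beltrametti and Sommese. We also answer a question of Ilic and Landsberg on spaces of symmetric matrices of constant rank.

## 1. Introduction

Let $X\subset\mathbb P^N$ be a smooth irreducible complex projective variety of dimension $n$, with dual variety $X^*$. Its *dual defect* is
$$k=\operatorname{def}X=N-1-\dim X^*,$$
with the convention $\operatorname{def}\mathbb P^n=n$. Usually $k=0$, and it is a classical problem to classify the exceptions.

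A *scroll* is a projective bundle over a smooth variety $W$ with linearly embedded fibres $\mathbb P^f$. If $f>\dim W$, its defect is $f-\dim W$. Beltrametti, Fania and Sommese [BFS] reduced the classification problem to Picard number one. Up to isomorphic projection, the known nonlinear examples of Picard number one are:

- the Grassmannians $G(2,2s+1)$, of defect $2$;
- the spinor tenfold $S_{10}\subset\mathbb P^{15}$, of defect $4$;
- their smooth linear sections of codimension less than the defect.

Beltrametti and Sommese [BS] conjectured that $k\le4$ for every nonlinear $X$ of Picard number one (see also [BJ, §1]).

**Previous results.** Ein [E2] proved that $X$ is a scroll if $k\ge n/2$. Ionescu and Russo [IR3] improved this to $k>(n+2)/3$, with $S_{10}$ the only non-scroll at equality. To our knowledge this is the best general bound. The case $n\le10$ is treated in [BFS].

In small codimension, Fedorov [Fe] recently completed Ein's classification [E1] of manifolds with smooth dual. He also proved that $k=0$ when $n\ge3(N-n)-2$, and a further version of his preprint extends this to Landman's conjectured range $n>2(N-n)$. We do not use these results, and we make no assumption on the codimension.

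**Theorem A.** *Let $X\subset\mathbb P^N$ be smooth, nondegenerate and nonlinear, of Picard number one. Then $\operatorname{def}X\le4$. Moreover:*

1. *$\operatorname{def}X=4$ if and only if $X$ is $S_{10}\subset\mathbb P^{15}$;*
2. *$\operatorname{def}X=3$ if and only if $X\subset\mathbb P^{14}$ is a smooth hyperplane section of $S_{10}$.*

**Theorem B.** *A smooth nondegenerate variety $X\subset\mathbb P^N$ has defect $k\ge3$ if and only if it is one of the following:*

1. *a scroll with fibres $\mathbb P^{k+\dim W}$ over a smooth variety $W$;*
2. *$S_{10}$, with $k=4$;*
3. *a smooth hyperplane section of $S_{10}$, with $k=3$;*
4. *a fibration over a smooth curve whose general fibre is $S_{10}\subset\mathbb P^{15}$, with $k=3$.*

*In particular, every smooth variety of defect at least five is a scroll.*

For $k\ge3$, Theorem A also proves the conjecture of Ionescu and Russo [IR3, §4] that a dual defective manifold with cyclic Picard group is a local quadratic entry locus variety. The cases $k=1,2$ with Picard number one are not settled here.

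Ilic and Landsberg [IL] attached to a manifold of defect $k>0$ a $\mathbb P^k$ of symmetric matrices of constant rank $n-k$. Its image bundle is the normal bundle $N_{L/X}$ of a general contact locus $L\cong\mathbb P^k$. They considered the spaces $\mathbb C^{2a+1}\subset\operatorname{Hom}(\Lambda^a,\Lambda^{a+1})$, doubled for odd $a$. For $a=1,2$ these come from $G(2,5)$ and $S_{10}$, and they asked whether those with $a\ge3$ also come from dual varieties [IL, 3.11].

**Corollary C.** *If $X$ is smooth of defect $k\ge5$, then $N_{L/X}\cong\mathcal O^{(n-k)/2}\oplus\mathcal O(1)^{(n-k)/2}$. Hence none of the above spaces with $a\ge3$ comes from the dual of a smooth variety.*

**Method.** Let $C$ be the variety of lines through a general point of $X$. A general pencil in the second fundamental form of $X$ has constant rank, and its vertices sweep out a subvariety of $C$. A Chern character computation on this subvariety produces a class in $H^4(C)$ that does not come from projective space. But $\dim C-\operatorname{codim}C=k-1$, whatever the codimension of $X$, so Barth's theorem gives $k\le4$ (§3). For $k=3,4$ we restrict the same class to the entry loci of $C$, and this determines $C$ (§§4–6).

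Fedorov [Fe] combines a related Chern character computation with Barth's theorem, in the case where $X$ has small codimension and $X^*$ is smooth. The use of $C$ to study dual defect follows Ionescu and Russo.

## 2. Conventions and quoted results

Cohomology has rational coefficients. The space $\mathbb P(V)$ parametrizes lines in $V$, and $h$ denotes the hyperplane class of the variety under discussion.

For a smooth $Z\subset\mathbb P(V)$, let $\hat T_Z\subset V\otimes\mathcal O_Z$ be the bundle of affine tangent spaces $\hat T_zZ$. It is dual to the first jet bundle of $\mathcal O_Z(1)$. Let $SZ$ be the secant variety, and let $\delta(Z)=2\dim Z+1-\dim SZ$ be the secant defect. We call $Z$ an *LQEL manifold* if $\delta(Z)>0$ and two general points lie on a quadric of dimension $\delta(Z)$ contained in $Z$.

We use the following results.

**(Q1)** [E1] If $k>0$, the contact locus of a general tangent hyperplane is a linear $\mathbb P^k$, and $n-k$ is even.

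**(Q2)** [BFS, Thm. 1.2], [E2, Thm. 1.7] If $k>0$, there is a Mori contraction $X\to W$, with $W$ normal, that contracts the general contact loci. Its general fibre $F$ is Fano, with $\operatorname{Pic}F=\mathbb Zh$ and $\operatorname{def}F=k+\dim W$. If $F$ is linear, then $X\to W$ is a scroll.

**(Q3)** [Hw], [IR3, Thm. 2.1, Prop. 2.2] Let $X$ be nonlinear, with $\operatorname{Pic}X=\mathbb Zh$ and $k>0$. Put
$$\varepsilon=\tfrac{n-k}2,\qquad m=\varepsilon+k-1 .$$
For $x$ in a dense open set $X^\circ$, the lines on $X$ through $x$ form a smooth irreducible nondegenerate variety $C_x\subset\mathbb P(T_xX)$, of dimension $m$ and codimension $\varepsilon\ge1$.

For such a line $\ell$, we have $\hat T_X|_\ell\cong\mathcal O^{m+2}\oplus\mathcal O(-1)^\varepsilon$. The space $P_\ell=H^0(\ell,\hat T_X)$ is the affine tangent space, along $\ell\setminus\{x\}$, to the cone of lines through $x$. Note that $P_\ell$ depends only on $\ell$.

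**(Q4)** [Ba] If $Z\subset\mathbb P^M$ is smooth, then $H^j(\mathbb P^M)\to H^j(Z)$ is an isomorphism for $j\le2\dim Z-M$. Projecting $Z$ isomorphically into $\mathbb P^{\dim SZ}$ gives
$$H^{2j}(Z)=\mathbb Qh^j\quad\text{for }2j<\delta(Z).$$

**(Q5)** [Ru, Thm. 2.3], [IR1, §1] An LQEL manifold $Z$ with $\delta(Z)\ge3$ is Fano, with $\operatorname{Pic}Z=\mathbb Zh$. Its variety of lines $Z'\subset\mathbb P(T_zZ)$ through a general point is a smooth irreducible LQEL manifold with $\delta(Z')=\delta(Z)-2$ and $SZ'=\mathbb P(T_zZ)$. The general entry locus of $Z'$ is a single quadric, and consequently $Z'$ is linearly normal.

**(Q6)** [IR2, Thm. 2.2] A nondegenerate linearly normal conic-connected manifold of dimension $d$ with $b_2\ge2$ is one of the following:

- a Segre variety $\mathbb P^a\times\mathbb P^b$;
- a hyperplane section of a Segre variety with $a,b\ge2$;
- the blow-up of $\mathbb P^d$ along a linear space of codimension at least two, embedded by the quadrics through that space.

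**(Q7)** [Mo], [HL] Let $G$ be $G(2,s)$ or a smooth hyperplane section of it, that is, a symplectic or odd symplectic Grassmannian. A Fano manifold of Picard number one is isomorphic to $G$ if its variety of minimal rational tangents at a general point is projectively equivalent to that of $G$.

**(Q8)** [Mu], [BKM] Suppose $\operatorname{Pic}X=\mathbb Zh$ with $h$ very ample, $-K_X=(n-2)h$, and $n\ge9$. Then $|h|$ embeds $X$ as a complete intersection or as a linear section of $S_{10}$.

**(Q9)** [Di, Ch. 5] An affine local complete intersection $A$ of pure dimension $d$ has $H^j_c(A)=0$ for $j<d$. A possibly singular complete intersection of dimension $d$ in projective space has the cohomology of projective space in degrees less than $d$.

We also use Terracini's lemma and the trisecant lemma. The latter says that a general secant line of a nondegenerate variety of codimension at least two meets it in exactly two reduced points.

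## 3. The bound $k\le4$

Until the end of the proof of Theorem A, $X$ is nondegenerate and satisfies the assumptions of (Q3). Its codimension is at least two, since the Gauss map of a smooth nonlinear hypersurface is finite.

Let
$$P=\{(x,H):H\text{ is tangent to }X\text{ at }x\}$$
be the conormal variety. It is a projective bundle over $X$, with fibres $P_x$. Let $\varphi:P\to\mathbb P^{N*}$ be the second projection, and let $\xi$ be the pullback of the hyperplane class. Then $\operatorname{Pic}P=\mathbb Zh\oplus\mathbb Z\xi$.

The Hessians $q_{x,H}$ of the hyperplane sections form a section $q$ of $S^2\Omega_X\otimes\mathcal O(h+\xi)$ on $P$. The fibre of $\varphi$ over $H$ is the singular scheme of $X\cap H$, so
$$\ker q_{x,H}\cong\ker d\varphi_{(x,H)} .\tag{1}$$
In particular, $q$ has corank $k$ at a general point of $P$.

**Lemma 3.1.** *The locus in $P$ where $q$ has corank greater than $k$ has codimension at least two.*

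*Proof.* Suppose it contains a divisor $\Delta$. This divisor misses the general fibre of $\varphi$, so its class is a nonzero multiple of $\xi$.

Let $P'$ be a component of the preimage under $\varphi$ of a general linear space of codimension $\dim X^*-1$. By Bertini's theorem, $P'$ is smooth of dimension $k+1$. Its Stein factorization is
$$P'\xrightarrow{\rho}B\xrightarrow{\nu}\mathbb P^{N*},$$
with $B$ a smooth curve.

The map $\rho$ is flat, $P'$ is embedded in $\mathbb P^N\times B$, and the general fibre of $\rho$ is a linear $\mathbb P^k$. Hence every fibre is a linear $\mathbb P^k$, and $\rho$ is smooth.

Since $\xi|_{P'}$ is not numerically trivial, $\Delta$ meets some fibre $F=\rho^{-1}(b)$. On $P'$ we have $\ker d\varphi\subset T_{P'}$, so (1) forces $d\nu_b=0$. Then $\ker d\varphi=T_{P'}$ at every point of $F$, and $q$ has constant rank $n-k-1$ along $F$.

The bundle $G=T_X|_F/\ker q$ therefore satisfies $G\cong G^*(1)$. On a line in $F$ this gives $2\deg G=n-k-1$, which is odd by (Q1). This is a contradiction. ∎

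Fix a general $x\in X$. Put $T=T_xX$ and $C=C_x\subset\mathbb P(T)$, and define
$$\mathcal N=(T\otimes\mathcal O_C)/\hat T_C=N_{C/\mathbb P(T)}(-1),\qquad\theta=2\operatorname{ch}_2(\mathcal N)\in H^4(C).$$
Every $q_{x,H}$ vanishes on $C$, because a line of $X$ through $x$ lies in every hyperplane tangent at $x$.

By Lemma 3.1, a general line $\mathbb P^1\subset P_x$ gives a pencil of quadratic forms $q_t$ on $T$ of constant rank $2\varepsilon$. Their kernels form a rank $k$ subbundle $M\subset T\otimes\mathcal O_{\mathbb P^1}$.

For general $t$, the space $M_t$ is the tangent space to a linear contact locus, so $\mathbb P(M_t)\subset C$. By continuity this holds for all $t$. We obtain a morphism
$$g:\Gamma=\mathbb P(M)\longrightarrow C .$$
On $\Gamma$, the class $\xi$ is the class of a fibre, so $\xi^2=0$ and $h^{k-1}\xi=1$.

**Proposition 3.2.** *In $H^4(\Gamma)$ we have $g^*\theta=g^*c_1(\mathcal N)\cdot\xi$.*

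*Proof.* Let $0\ne v\in M_t$, and let $v(s)=v+sv'+\cdots$ be an arc in the affine cone over $C$. Then
$$0=q_t(v(s))=s^2q_t(v')+O(s^3).$$
So $q_t$ vanishes on $\hat T_vC$. Also $M_t\subset\hat T_vC$, since $\mathbb P(M_t)\subset C$.

Thus $\hat T_vC/M_t$ is an isotropic subspace of dimension $m+1-k=\varepsilon$ in the nondegenerate quadratic space $T/M_t$ of dimension $2\varepsilon$. It is therefore its own orthogonal complement. As the pencil takes values in $\mathcal O(\xi)$, we get an isomorphism of bundles on $\Gamma$:
$$g^*\hat T_C/M\cong g^*\mathcal N^*\otimes\mathcal O(\xi).$$
Hence
$$\operatorname{ch}M+e^\xi g^*\operatorname{ch}\mathcal N^*+g^*\operatorname{ch}\mathcal N=n .$$
Since $M$ comes from a curve, $\operatorname{ch}_2M=0$. The component of this equation in $H^4$ is therefore
$$2g^*\operatorname{ch}_2\mathcal N-\xi\,g^*c_1(\mathcal N)=0 .\qquad∎$$

**From now on assume $k\ge3$.**

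**Corollary 3.3.** *The class $\theta$ has degree zero on some plane in $C$, and $\theta\notin\mathbb Qh^2$. Moreover $\varepsilon\ge2$, and*
$$k\le\delta(C)\le4 .$$

*Proof.* We have $\delta(C)\ge2m+1-(n-1)=k\ge3$. By (Q4), $H^2(C)=\mathbb Qh$, so $c_1(\mathcal N)=eh$ for some $e$. The bundle $\det\mathcal N$ is the pullback of an ample bundle under the Gauss map of $C$. This map is nonconstant because $C$ is not linear, so $e>0$.

By Proposition 3.2, $g^*\theta=eh\xi$. This class vanishes on a plane in $\mathbb P(M_t)\cong\mathbb P^{k-1}$. It is not zero, because $g^*\theta\cdot h^{k-2}=e$. Hence $\theta\notin\mathbb Qh^2$, and (Q4) gives $\delta(C)\le4$.

Finally, if $\varepsilon=1$ then $\theta=c_1(\mathcal N)^2\in\mathbb Qh^2$, which we have just excluded. ∎

This proves the conjecture of Beltrametti and Sommese. To treat $k=3,4$ we need to know that $\theta$ comes from $X$.

Let $\pi:\mathcal U=\mathbb P(\mathcal O\oplus\mathcal O(-1))\to C$ be the universal line, with evaluation map $\mathrm{ev}:\mathcal U\to X$. Put
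$$\tau=\pi_*\mathrm{ev}^*:H^{j+2}(X)\to H^j(C).$$
Then $\tau(h^3)=h^2$. The next lemma is a weak form of a computation in [AC].

**Lemma 3.4.** *There is a class $\beta\in H^6(X)$ with $\tau(\beta)=\theta$. In particular, $H^6(X)\ne\mathbb Qh^3$.*

*Proof.* By (Q3), $R\pi_*\mathrm{ev}^*\hat T_X$ is the bundle with fibres $P_\ell$. This bundle is an extension of $\hat T_C$ by $\mathcal O_C$. Also $c_1(T_\pi)=2\,\mathrm{ev}^*h-\pi^*h$. Grothendieck–Riemann–Roch therefore gives
$$\theta=-2\operatorname{ch}_2\hat T_C\in\tau H^6(X)+h\,\tau H^4(X)+\mathbb Qh^2 .$$
Since $H^2(C)=\mathbb Qh$, the last two summands lie in $\mathbb Q\,\tau(h^3)$. ∎

## 4. Entry loci

In this section, $Z\subset\mathbb P(V)$ is smooth, irreducible and nondegenerate, of dimension $s$ and codimension at least two.

Let $\widetilde Z\subset Z\times Z\times G(2,V)$ be the blow-up of the diagonal. Its points are triples $(y,z,\text{secant line})$. We write:

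- $E$ for the exceptional divisor and for its pullbacks;
- $\iota$ for the involution exchanging $y$ and $z$, whose fixed locus is $E$;
- $U$ for the tautological rank two bundle;
- $\alpha_1,\alpha_2$ for the pullbacks of a class $\alpha$ on $Z$ under the projections $\mathrm{pr}_1,\mathrm{pr}_2$.

The map $\mathcal O(-h_1)\oplus\mathcal O(-h_2)\to U$ is an isomorphism outside $E$, and $\det U=\mathcal O(E-h_1-h_2)$. Put $\mathbb S_Z=\mathbb P(U)$. The natural map $\sigma_Z:\mathbb S_Z\to\mathbb P(V)$ has image $SZ$.

Let $p\notin Z$. On $\sigma_Z^{-1}(p)$, both projections to $Z$ are finite, and both maps $\mathcal O(-h_i)\to U/\langle p\rangle$ are isomorphisms. Hence
$$\mathcal O(h_1)\cong\mathcal O(h_2)\cong\mathcal O(E)\quad\text{is ample on }\sigma_Z^{-1}(p).\tag{2}$$
We denote this class by $h$.

Suppose $\delta(Z)\ge1$. Let $p\in SZ$ be general, and let $D$ be a component of $\sigma_Z^{-1}(p)$. We call $D$ an *entry locus*. It has the following properties.

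- By generic smoothness and (2), $D$ is smooth of dimension $\delta(Z)$, and $R=D\cap E$ is a smooth divisor in $|h|$. In particular, $D$ is $\iota$-stable.
- The map $\mathrm{pr}_1$ embeds $R$ in $Z$. The tangent space to $Z$ at each point of $R$ contains $p$.
- The quotient $\bar D=D/\iota$ is smooth, and $D\to\bar D$ is a double cover ramified along $R$.
- By the trisecant lemma, the finite maps $D\to Z$ and $\bar D\to\mathbb P(V/\langle p\rangle)$ are birational onto their images.

The canonical bundle formulas for a blow-up and a projective bundle, together with (2), give
$$K_D=(K_Z)_1+(K_Z)_2+sh .\tag{3}$$

The next lemma extends the usual proof of Barth's theorem by hard Lefschetz.

**Lemma 4.1.** *Let $2j\le s$. Let $\Pi\subset\mathbb P(V)$ be a general linear space of codimension $2s+1-2j$, and put $\mathcal D=\sigma_Z^{-1}(\Pi)$. If $\alpha\in H^{2j}(Z)$ satisfies $\alpha_1=\alpha_2$ on $\mathcal D$, then $\alpha\in\mathbb Qh^j$.*

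*Proof.* The pushforward of $[\mathcal D]$ to $\widetilde Z$ is a Segre class of $U$. Outside $E$ it equals $\sum_{a+b=2s-2j}h_1^ah_2^b$, so the difference of these two classes is pushed forward from $E$. The class $\alpha_1-\alpha_2$ vanishes on both $E$ and $\mathcal D$. Hence
$$(\alpha_1-\alpha_2)\sum_{a+b=2s-2j}h_1^ah_2^b=0$$
on $\widetilde Z$, and therefore on $Z\times Z$.

The Künneth component in $H^*(Z)\otimes H^{2s}(Z)$ reads
$$h^{s-2j}\alpha\otimes h^s=h^{s-j}\otimes h^{s-j}\alpha .$$
So $h^{s-2j}\alpha\in\mathbb Qh^{s-j}$, and hard Lefschetz gives $\alpha\in\mathbb Qh^j$. ∎

We will also need to go one step beyond (Q4) in a special case.

**Lemma 4.2.** *Suppose $\delta(Z)=6$ and $-K_Z=\frac{s+5}2h$. Then $H^6(Z)=\mathbb Qh^3$.*

*Proof.* We show that an entry locus lies in a seven-dimensional complete intersection contained in $Z$.

*Step 1: an entry locus is an intersection of two quadrics.* By (3), $K_D=-5h$, so $K_{\bar D}=-6h$. By Kobayashi–Ochiai [KO], $\bar D$ is a smooth six-dimensional quadric. Its finite birational map to $\mathbb P(V/\langle p\rangle)$ is given by sections of $\mathcal O(1)$, so it is the standard embedding in a $\mathbb P^7$.

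The cover $D\to\bar D$ is branched along a quadric section. Thus $|h|$ embeds $D$ as a smooth intersection of two quadrics in $\mathbb P^8$. The span of $\mathrm{pr}_1(D)$ contains $p$ and projects onto the above $\mathbb P^7$, so $\mathrm{pr}_1$ is this embedding.

We identify $D$ with its image. One of the quadrics containing it is a cone with vertex $p$.

*Step 2: moving $p$ along a secant line.* Fix general $y,z\in Z$. For general $p$ on the line $yz$, let $D_p$ be the entry locus through $(y,z)$. Let $V_p\subset V$ be its span, of vector dimension $9$. Put $K=\hat T_yZ\cap\hat T_zZ$, which has dimension $6$ by Terracini's lemma.

The spaces $\hat T_yD_p$ and $\hat T_zD_p$ have dimension $7$. Both lie in the $8$-dimensional tangent space to the cone along $yz$, so their intersection is $K$. Therefore
$$\hat T_yD_p=K+\langle y\rangle,\qquad\hat T_zD_p=K+\langle z\rangle$$
do not depend on $p$. The space $G=K+\langle y,z\rangle$ is a hyperplane in every $V_p$.

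Every quadric in $\mathbb P(V_p)$ containing $D_p$ has rank at least $8$, so none vanishes on $\hat T_yD_p$. Hence the second fundamental form of $D_p$ at $y$ spans its normal space in $\mathbb P(V_p)$.

It follows that $(V_p+\hat T_yZ)/\hat T_yZ$ is spanned by the values of the second fundamental form of $Z$ on $T_yD_p$. Thus $A_y=V_p+\hat T_yZ$ does not depend on $p$. The same holds for $A_z=V_p+\hat T_zZ$.

We have $(G+\hat T_yZ)\cap(G+\hat T_zZ)=G$. The two spaces on the left have codimension at most one in $A_y$ and $A_z$ respectively. So all the $V_p$ lie in the fixed space $V'=A_y\cap A_z$, and $\dim V'\le10$. Equality requires
$$A_y\ne G+\hat T_yZ\quad\text{and}\quad A_z\ne G+\hat T_zZ .\tag{4}$$

The singular quadrics containing a smooth intersection of two quadrics have only finitely many vertices. So $D_p$ moves with $p$. The closure $Y$ of the union of the $D_p$ is an irreducible sevenfold in $Z\cap\mathbb P(V')$.

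*Step 3: $Y$ is a complete intersection.* If $V_p$ is constant, then $Y$ is a hypersurface in $\mathbb P^8$. Otherwise $\dim V'=10$, condition (4) holds, and $\mathbb P(V_p)$ is a general member of the pencil of hyperplanes of $\mathbb P(V')$ through $\mathbb P(G)$.

We claim that $Z$ contains no hypersurface of $\mathbb P(G)$. Such a hypersurface would meet the line $yz$, hence would contain $y$ or $z$, say $y$. It would be smooth at $y$, with tangent space $G\cap\hat T_yZ=\hat T_yD_p$. Computing the second fundamental form along it would give $A_y=G+\hat T_yZ$, contrary to (4). This proves the claim.

Consequently, for general $p$, every component of $Y\cap\mathbb P(V_p)$ is a member $D_{p'}$ of the family, and so passes through $y$. By (4), $\dim(V_p\cap\hat T_yZ)=7$. Thus $Z\cap\mathbb P(V_p)$ coincides with $D_p$ near $y$, as a scheme.

So $Y\cap\mathbb P(V_p)$ is generically reduced with support $D_p$. By Hironaka's lemma [Ha, III.9.12], it equals $D_p$. In particular $\deg Y=4$.

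In $\mathbb P(V')$, the vanishings $H^1(\mathcal I_Y)=0$ and $H^1(\mathcal I_{D_p/\mathbb P(V_p)}(1))=0$ give $H^1(\mathcal I_Y(1))=0$. Hence the two quadrics defining $D_p$ lift to quadrics containing $Y$. By degree, these cut out $Y$.

*Step 4: conclusion.* By (Q9), $H^6(Y)=\mathbb Qh^3$. So for every $\alpha\in H^6(Z)$, the class $\alpha_1|_D$ is a multiple of $h^3$. Hence $\alpha_2|_D=\iota^*(\alpha_1|_D)=\alpha_1|_D$.

In Lemma 4.1 with $j=3$, the space $\Pi$ meets $SZ$ in finitely many general points. So $\mathcal D$ is a disjoint union of entry loci, and that lemma gives $\alpha\in\mathbb Qh^3$. ∎

## 5. The entry loci of $C$ are quadrics

Write $\delta=\delta(C)$. By Corollary 3.3, $3\le k\le\delta\le4$, and §4 applies to both $X$ and $C$. For $v\in C$, let $\ell_v$ be the corresponding line on $X$.

**Proposition 5.1.** *Let $u\in SC$ be general. Every entry locus $D\subset\sigma_C^{-1}(u)$ maps birationally onto a quadric hypersurface in a $\mathbb P^{\delta+1}$ containing $u$. In particular, $C$ is an LQEL manifold.*

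*Proof.* We compare the entry loci of $C$ with fibres of $\sigma_X$.

*Step 1: pairs of points joined by two lines.* Consider the noncollinear triples $(x,y,z)$ such that $x\in X^\circ$ and the lines $xy$, $xz$ lie on $X$. They form an irreducible variety of dimension $n+2m+2$. Let $\Xi\subset X\times X$ be the closure of the set of pairs $(y,z)$ so obtained. We estimate $\dim\Xi$ as in [IR4, §3].

The fibre over a general $(y,z)\in\Xi$ lies in the intersection of the cones of lines through $y$ and through $z$. By (Q3), these cones have tangent spaces $\hat T_vC_x$ and $\hat T_wC_x$ at $x$, where $v,w$ are the directions of $xy,xz$. By Terracini's lemma, these two spaces meet in dimension $\delta$. Hence
$$\dim\Xi\ge n+2m+2-\delta=2n+k-\delta\ge2n-1 .\tag{5}$$

Let $\Sigma\subset\mathbb S_X$ be the preimage of the strict transform of $\Xi$. By (5), $\Sigma$ is either $\mathbb S_X$ or a divisor in it, so it is a local complete intersection. Put
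$$S=\sigma_X(\Sigma),\qquad d=\dim\Sigma-\dim S .$$
The variety $S$ is the closure of the union of the planes $\langle x,y,z\rangle$. It is not contained in $X$, since $SC\ne C$.

Let $A\subset X\times S$ be the closure of the set of pairs $(x,p)$ with $p$ in such a plane $\langle x,y,z\rangle$. It is irreducible and dominates $S$. Its fibre over a general $x$ is the cone over $SC_x$ with vertex $x$. By (5),
$$\dim A=n+2m+2-\delta\le\dim\Sigma-1 .$$

Fix a general $(x,p)\in A$, and let $u\in SC$ be the direction of the line $xp$. Then $u$ is general in $SC$, and $p\notin X$. The fibre $A_p\subset X$ is smooth at $x$, of dimension at most $d-1$.

*Step 2: the proposition holds if $d\le\delta+2$.* Let $D\subset\sigma_C^{-1}(u)$ be an entry locus, and view $R=D\cap E$ inside $C$.

For $v\in R$, the tangent space to $C$ at $v$ contains $u$. So $p\in\mathbb P(P_{\ell_v})$. For every $y\in\ell_v\cap X^\circ$, the space $\mathbb P(P_{\ell_v})$ is the cone over a tangent space of $C_y$, by (Q3). It therefore lies in the cone over $SC_y$. This shows that $\ell_v\subset A_p$.

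Hence $R\subset\mathbb P(T_xA_p)$, a projective space of dimension at most $d-2\le\delta$. Since $\dim R=\delta-1\ge2$, the variety $R$ is a linear space or a hypersurface in $\mathbb P^\delta$. So $h^0(R,\mathcal O(h))\le\delta+1$. As $R\in|h|$, we get
$$h^0(D,\mathcal O(h))\le\delta+2 .$$

Thus $\mathrm{pr}_1(D)$ is a hypersurface in a $\mathbb P^{\delta+1}$. This space contains a general secant line of $C$ through $u$, and both secant points lie on the hypersurface. By the trisecant lemma, the hypersurface has degree two.

*Step 3: if $\delta=4$, then $d\le6$.* Suppose $d\ge7$, and put $\Phi=\Sigma\cap\sigma_X^{-1}(p)$. As a general fibre of $\Sigma\to S$, it is a local complete intersection of pure dimension $d$.

By (2), $\Phi\setminus E$ is affine. By (Q9), the restriction $H^6(\Phi)\to H^6(\Phi\cap E)$ is injective. The two projections to $X$ agree on $E$. So the class $\beta$ of Lemma 3.4 satisfies
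$$\beta_1=\beta_2\quad\text{on }\Phi .\tag{6}$$

Let $D\subset\sigma_C^{-1}(u)$ be an entry locus. A point $(v,w,\lambda)$ of $D$ determines a plane containing $\ell_v$, $\ell_w$ and $p$. Projection from $p$ identifies $\ell_v$ with $\ell_w$. This identifies the two pullbacks of $\mathcal U$ to $D$; call the resulting $\mathbb P^1$-bundle $\mathcal U_D$.

Sending a pair of corresponding points $y\in\ell_v$, $z\in\ell_w$ to $(y,z,\overline{py})$ defines a morphism $\mathcal U_D\to\Phi$. Indeed, the image lies in $\Phi$ on the dense set where $v\ne w$ and $y\ne x$, and $\Phi$ is closed.

Pull (6) back to $\mathcal U_D$ and integrate over the fibres. Since $\tau(\beta)=\theta$, we get $\theta_1=\theta_2$ on $D$.

Now apply Lemma 4.1 to $C$ with $j=2$. As $\delta=4$, the variety $\mathcal D$ is a disjoint union of entry loci. So $\theta\in\mathbb Qh^2$, contradicting Corollary 3.3.

*Step 4: if $\delta=3$, then $d\le5$.* Here $k=3$. By (5), $\Sigma=\mathbb S_X$, so $d=\delta(X)$. By (Q3),
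$$-K_X=(m+2)h=\tfrac{n+5}2h .$$
By Lemma 3.4, $H^6(X)\ne\mathbb Qh^3$. So (Q4) excludes $d\ge7$, and Lemma 4.2 excludes $d=6$.

In both cases $d\le\delta+2$, so Step 2 applies. ∎

## 6. The classification

By Proposition 5.1 and (Q5), $C$ is Fano with $\operatorname{Pic}C=\mathbb Zh$. Let $C'$ be its variety of lines through a general point.

**Lemma 6.1.** $b_2(C')\ge2$.

*Proof.* Suppose $b_2(C')=1$. A plane in $C$ through the chosen point gives a line in $C'$. The degree of $\theta$ on the plane equals the degree on that line of a fixed class in $H^2(C')$, obtained by integrating $\theta$ over the universal line. So there is a proper closed subset $C_{\rm bad}\subset C$ with the following property:

$$\text{for }v\notin C_{\rm bad},\text{ the class }\theta\text{ has the same degree on all planes in }C\text{ through }v.\tag{7}$$

Take $\Pi$ and $\mathcal D$ as in Lemma 4.1, for $Z=C$ and $j=2$. By Bertini's theorem, $\mathcal D$ is smooth of pure dimension four and transverse to $E$. We show that $\theta_1=\theta_2$ on $\mathcal D$. By Lemma 4.1, this contradicts Corollary 3.3.

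The subset of $\mathbb S_C$ where both points lie in $C_{\rm bad}$ has codimension at least two. Since $\Pi$ is general, the same holds in $\mathcal D$. Hence:

$$\mathrm{pr}_1\text{ maps no }\iota\text{-stable subvariety of codimension at most one in }\mathcal D\text{ into }C_{\rm bad}.\tag{8}$$

*The case $\delta=4$.* Each component $D$ of $\mathcal D$ is an entry locus. By Proposition 5.1, $\bar D$ maps finitely and birationally onto $\mathbb P^4$, hence isomorphically. So $D$ is a smooth four-dimensional quadric.

The group $H_4(D)$ is spanned by the two families of planes, which $\iota$ exchanges. Planes of both families pass through every point. By (7) and (8), $\theta_1$ has the same degree on the two families. Hence $\theta_1=\theta_2$ on $D$.

*The case $\delta=3$.* Now $k=3$, and $\Pi$ is a line disjoint from $C$. Let $\mathcal D\to B\to\Pi$ be the Stein factorization, with $B$ a smooth curve.

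By Proposition 5.1, the image in $C$ of a general fibre $\mathcal D_b$ spans a $\mathbb P^4$ containing the corresponding point of $\Pi$. These spans extend to a $\mathbb P^4$-bundle over $B$. Projection from the points of $\Pi$ gives a $\mathbb P^3$-bundle, onto which $\mathcal D/\iota$ maps finitely and birationally, hence isomorphically.

Thus $\mathcal D$ is a double cover of a $\mathbb P^3$-bundle over $B$, branched along a smooth divisor of relative degree two. The fibres of this divisor have corank at most one. Indeed, for a local equation $q_0+tq_1+\cdots$, any zero of $q_1$ on $\mathbb P(\ker q_0)$ would be a singular point. So each $\mathcal D_b$ is a three-dimensional quadric of rank five or four.

If the rank is five, $\iota$ acts trivially on $H^*(\mathcal D_b)$. The anti-invariant part of the direct image of $\mathbb Q_{\mathcal D}$ on $B$ is therefore supported at the finitely many points where the rank is four. Hence the anti-invariant class $\theta_1-\theta_2$ vanishes if its restriction to each such fibre does.

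A fibre of rank four is a cone over $\mathbb P^1\times\mathbb P^1$. Its $H_4$ is spanned by two families of planes, which $\iota$ exchanges, and each family covers the fibre. By (7) and (8), $\theta_1-\theta_2$ vanishes on the fibre. ∎

**Proposition 6.2.** *Either $k=4$ and $n=10$, or $k=3$ and $n=9$.*

*Proof.* Put $d=\dim C'$. By (Q5) and Lemma 6.1, $C'$ is one of the varieties in (Q6). Its secant variety fills its ambient space, which has dimension $2d+1-\delta(C')\le2d$. We go through the list.

- A Segre variety has secant defect $2$. So $ab+a+b=2(a+b)-1$, that is, $(a-1)(b-1)=0$.
- For a hyperplane section of a Segre variety we would need $ab+a+b-1\le2(a+b-1)$. This is impossible for $a,b\ge2$.
- For the blow-up of $\mathbb P^d$ along $\mathbb P^t$ we need $\binom{d+2}2-\binom{t+2}2\le2d+1$. This forces $t=d-2$.

So $C'$ is either $\mathbb P^1\times\mathbb P^{d-1}\subset\mathbb P^{2d-1}$, with $\delta=4$, or the rational normal scroll $S(1,\dots,1,2)\subset\mathbb P^{2d}$, with $\delta=3$.

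These are the varieties of lines through a general point of $G(2,d+2)$ and of a smooth hyperplane section of $G(2,d+3)$, respectively. By (Q7), $C$ is isomorphic to $G(2,s)$ or to a smooth hyperplane section of it, for some $s\ge4$. Under this isomorphism $h$ is the Plücker class.

The class $\theta=-2\operatorname{ch}_2\hat T_C$ depends only on the pair $(C,h)$, and it is compatible with hyperplane sections. For the Plücker embedding, the twisted normal bundle is $\Lambda^2Q$, where $Q$ is the universal quotient bundle. Hence
$$\theta=h^2+2(s-4)\operatorname{ch}_2Q .$$
On the two types of planes in $G(2,s)$, the class $2\operatorname{ch}_2Q$ has degrees $-1$ and $1$. So $\theta$ has degree $5-s$ or $s-3$ on every plane in $C$. By Corollary 3.3 it has degree zero on some plane. Therefore $s=5$.

Recall that $n=2m+2-k$. If $C\cong G(2,5)$, then $n=14-k$. Since $C\subset\mathbb P^{n-1}$ is nondegenerate, $n\le h^0(C,\mathcal O(1))=10$. So $k=4$ and $n=10$. In the other case $m=5$ and $\delta=3$, so $k=3$ and $n=9$. ∎

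**Proof of Theorem A.** Suppose $k\ge3$. By (Q2), $\operatorname{Pic}X=\mathbb Zh$, so Proposition 6.2 applies. In both of its cases $n\ge9$ and $-K_X=(n-2)h$.

By Lemma 3.4 and (Q9), $X$ is not isomorphic to a complete intersection. By (Q8), $|h|$ embeds $X$ as $S_{10}\subset\mathbb P^{15}$ or as a smooth hyperplane section of it in $\mathbb P^{14}$. The secant varieties of these two manifolds fill their ambient spaces [Za], so neither has an isomorphic projection. Hence this embedding is the given one.

Conversely, $S_{10}$ is self-dual, so it has defect $4$. Its smooth hyperplane sections have defect $3$ [E1], [E2]. ∎

**Proof of Theorem B.** Let $X\to W$ be as in (Q2), with general fibre $F$. If $F$ is linear, we are in case 1. Otherwise Theorem A, applied to $F$ in its span, gives
$$k+\dim W=\operatorname{def}F\le4 .$$
Since $k\ge3$, the pair $(k,\dim W)$ is $(4,0)$, $(3,0)$ or $(3,1)$. By Theorem A, these are cases 2, 3 and 4.

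For the converse, only case 4 needs comment. Let $H$ be tangent to $X$ at a point $x$ of a general fibre $F\cong S_{10}$. Then $H$ is tangent to $F$ along a $\mathbb P^4$ through $x$. The normal bundle of $F$ is trivial, so on this $\mathbb P^4$ tangency to $X$ is one linear condition. Hence $k\ge3$. Since $X$ is neither a scroll nor $S_{10}$, the first part gives $k=3$. (A scroll fibre of dimension at least seven would lie in a fibre over the curve, but $S_{10}$ contains no linear space of dimension greater than four.) ∎

**Proof of Corollary C.** By Theorem B, $X$ is a scroll over a base of dimension $\varepsilon=(n-k)/2$. The contact locus $L$ lies in a fibre $\mathbb P^{k+\varepsilon}$. This gives an exact sequence
$$0\to\mathcal O_L(1)^\varepsilon\to N_{L/X}\to\mathcal O_L^\varepsilon\to0,$$
which splits because $H^1(L,\mathcal O(1))=0$.

The spaces in [IL, 2.12] have projective dimension $k=2a$. Their image bundle is $\Lambda^a(T_{\mathbb P^{2a}}(-1))$, or two copies of it after doubling. This is not a sum of line bundles, so the cases $a\ge3$ do not occur. ∎

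## References

[AC] C. Araujo, A.-M. Castravet, *Polarized minimal families of rational curves and higher Fano manifolds*, Amer. J. Math. 134 (2012).

[Ba] W. Barth, *Transplanting cohomology classes in complex-projective space*, Amer. J. Math. 92 (1970).

[BFS] M. Beltrametti, M. L. Fania, A. Sommese, *On the discriminant variety of a projective manifold*, Forum Math. 4 (1992), 529–547.

[BJ] P. Biran, Y. Jerby, *The symplectic topology of projective manifolds with small dual*, arXiv:1107.0174.

[BKM] A. Bayer, A. Kuznetsov, E. Macrì, *Mukai models of Fano varieties*, preprint, 2025.

[BS] M. Beltrametti, A. Sommese, *The Adjunction Theory of Complex Projective Varieties*, de Gruyter, 1995.

[Di] A. Dimca, *Sheaves in Topology*, Springer, 2004.

[E1] L. Ein, *Varieties with small dual varieties, I*, Invent. Math. 86 (1986).

[E2] L. Ein, *Varieties with small dual varieties, II*, Duke Math. J. 52 (1985).

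[Fe] T. Fedorov, *On dual varieties of smooth projective varieties*, arXiv:2611.34498; a further version is titled *On smooth projective varieties with positive duality defect*.

[Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[HL] J.-M. Hwang, Q. Li, *Characterizing symplectic Grassmannians by varieties of minimal rational tangents*, J. Differential Geom. 119 (2021); arXiv:1901.00357.

[Hw] J.-M. Hwang, *Geometry of minimal rational curves on Fano manifolds*, ICTP Lecture Notes 6, 2001.

[IL] B. Ilic, J. M. Landsberg, *On symmetric degeneracy loci, spaces of symmetric matrices of constant rank and dual varieties*, Math. Ann. 314 (1999). Numbering follows the 1996 preprint.

[IR1] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compos. Math. 144 (2008).

[IR2] P. Ionescu, F. Russo, *Conic-connected manifolds*, J. Reine Angew. Math. 644 (2010).

[IR3] P. Ionescu, F. Russo, *On dual defective manifolds*, Math. Res. Lett. 21 (2014); arXiv:1209.2049.

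[IR4] P. Ionescu, F. Russo, *Remarks on defective Fano manifolds*, arXiv:1702.00625.

[KO] S. Kobayashi, T. Ochiai, *Characterizations of complex projective spaces and hyperquadrics*, J. Math. Kyoto Univ. 13 (1973).

[Mo] N. Mok, *Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents*, AMS/IP Stud. Adv. Math. 42, 2008.

[Mu] S. Mukai, *Biregular classification of Fano 3-folds and Fano manifolds of coindex 3*, Proc. Nat. Acad. Sci. USA 86 (1989).

[Ru] F. Russo, *Varieties with quadratic entry locus, I*, Math. Ann. 344 (2009).

[Za] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, Amer. Math. Soc., 1993.
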